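\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Bl}{\mathrm{Bl}}

\begin{document}

\title{Nash's rationality conjecture up to blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nash conjectured that every closed connected $\mathcal{C}^\infty$-manifold is the real locus of a smooth projective rational variety. This is known to fail in every dimension $n\geq2$. We prove that it holds in all dimensions once the manifold has been blown up finitely many times along smooth submanifolds. The variety can be obtained from $\PP^n$ by blow-ups defined over $\Q$. The main step is to show that every sequence of $\mathcal{C}^\infty$ blow-ups of the real locus of a smooth projective variety is dominated by a sequence of algebraic ones.
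\end{abstract}

\maketitle

\section*{Introduction}

A \emph{rational model} of a closed $\mathcal{C}^\infty$-manifold $M$ of dimension $n$ is a smooth projective real variety $X$, birational to $\PP^n$ over $\R$, whose real locus is diffeomorphic to $M$. Without the rationality condition, such an $X$ always exists, by the theorem of Nash and Tognoli \cite{Na52,To73}. Nash conjectured that a connected $M$ always has a rational model. Two examples show how this can fail, and what happens when one blows up $M$.

\begin{enumerate}
\item An orientable surface of genus $g\geq2$ has no rational model, by a theorem of Comessatti \cite{Co14}. Its blow-up at one point is a connected sum of $2g+1$ copies of $\RP^2$. This is the real locus of the blow-up of $\PP^2$ at $2g$ real points.
\item An orientable hyperbolic $3$-manifold has no rational model. Blowing up a point now adds a summand $\RP^3$. By Koll\'ar's classification \cite{Ko98}, with at most finitely many exceptions, no number of such blow-ups produces a manifold having a rational model.
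\end{enumerate}

Negatively curved manifolds are counterexamples to the conjecture in every dimension $n\geq3$, by work of Viterbo and Eliashberg, see \cite{Kh02}. The first example suggests that blow-ups may remove the obstruction. The second shows that centers of positive dimension have to be allowed.

\begin{defn}\label{def:dom}
Let $M$ and $N$ be closed $\mathcal{C}^\infty$-manifolds. We write $N\succeq M$ if $N$ is diffeomorphic to a manifold obtained from $M$ by finitely many successive blow-ups along $\mathcal{C}^\infty$-submanifolds. We call $M$ \emph{rational up to blow-ups} if some $N\succeq M$ has a rational model.
\end{defn}

\begin{question}\label{q:main}
Is every closed connected manifold rational up to blow-ups?
\end{question}

The study of Nash's conjecture by means of blow-ups goes back to Akbulut and King \cite{AK91} and to Benedetti and Marin \cite{BM92}, who treated dimension three. We regard that case of Question~\ref{q:main} as theirs. Building on \cite{BM92}, Koll\'ar \cite{Ko02} proved that every closed connected $3$-manifold is the real locus of a rational Moishezon manifold, which in general is not projective. The closest result valid in all dimensions is Mikhalkin's solution of the \emph{topological Nash conjecture} \cite{Mi97}: every closed connected $n$-manifold is obtained from $\RP^n$ by $\mathcal{C}^\infty$ blow-ups and blow-downs. We refer to \cite[Chapter 6]{Ma20} for a survey.

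Mikhalkin's theorem does not produce an algebraic variety, because its centers are arbitrary submanifolds. Closed submanifolds of $\R^n$ can be approximated by nonsingular algebraic subsets, by a recent theorem of Banecki \cite{Ba26a}. In other ambient varieties this fails, even when the bordism obstruction vanishes \cite{Be24,Ba26b}. It already fails in a blow-up of $\PP^4$, see Example~\ref{ex:nonalg}. We get around this difficulty and answer Question~\ref{q:main} in every dimension.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected $\mathcal{C}^\infty$-manifold of dimension $n\geq1$. There is a sequence of blow-ups $X\to\cdots\to\PP^n$ along smooth centers defined over $\Q$ such that $X(\R)\succeq M$. In particular, $M$ is rational up to blow-ups.
\end{thm}

To our knowledge, this is new for all $n\geq4$. It is obtained by combining Mikhalkin's theorem with the following comparison between smooth and algebraic blow-ups.

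\begin{thm}\label{thm:cofinal}
Let $X$ be a smooth projective variety over a subfield $k$ of $\R$, and let $N\succeq X(\R)$. There is a sequence of blow-ups $X'\to\cdots\to X$ along smooth centers defined over $k$ such that $X'(\R)\succeq N$.
\end{thm}

The proof does not try to make a given center $C\subset X(\R)$ algebraic. We only place $C$, as an analytic submanifold, inside a singular subvariety $V$ of the same dimension, and we then resolve $V$. The multiplicity of $V$ is locally constant along each center of Hironaka's resolution. This forces every real component of such a center either to lie in $C$ or to miss $C$. In both cases its blow-up can be exchanged with that of $C$.

Section~\ref{sec:gen} contains the facts we need on smooth blow-ups, and Section~\ref{sec:alg} the proof of Theorem~\ref{thm:cofinal}. In Section~\ref{sec:models} we prove Theorem~\ref{thm:main}, with $\PP^n$ replaced by an arbitrary variety. We also deduce that real loci of rational varieties represent all mod $2$ homology classes.

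\section{Generalities on real blow-ups}\label{sec:gen}

\subsubsection*{Terminological conventions}
\begin{enumerate}
\item A \emph{manifold} is a compact $\mathcal{C}^\infty$-manifold without boundary, whose components all have the same dimension. The symbol $\approx$ means diffeomorphic. A \emph{center} in a manifold is a compact submanifold without boundary of constant positive codimension, possibly empty.
\item We fix a subfield $k$ of $\R$. A \emph{smooth projective variety} is geometrically integral over $k$. A \emph{subvariety} is an integral closed $k$-subscheme, which may be singular or geometrically reducible. Real and complex loci carry the euclidean topology.
\item An \emph{algebraic tower} $X'\to X$ is a finite composition of blow-ups along smooth subvarieties of positive codimension.
\end{enumerate}

\subsection{Exchanging two blow-ups}

Let $C\subset M$ be a center of codimension $r$. On a small open set $U\subset M$, write $C\cap U=u^{-1}(0)$ for a submersion $u\colon U\to\R^r$. The blow-up $\beta_C\colon\Bl_CM\to M$ is given over $U$ by
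\[
\{(p,\ell)\in U\times\RP^{r-1}\;:\;u(p)\in\ell\}.
\]
Two choices of $u$ differ locally by an invertible matrix of smooth functions, so these pieces glue. The map $\beta_C$ is proper and surjective with connected fibers, and it identifies a dense open subset of $\Bl_CM$ with $M\setminus C$. In particular, it induces a bijection on connected components.

A disconnected center can be blown up one component at a time. If $Z$ is a smooth subvariety of a smooth projective variety $X$, the local description gives $(\Bl_ZX)(\R)=\Bl_{Z(\R)}X(\R)$.

The next lemma is the $\mathcal{C}^\infty$ form of two standard rules of algebraic geometry.

\begin{lem}\label{lem:exchange}
Let $C$ and $Z$ be centers in a manifold $M$. Assume that one of the following holds:

a) $C$ and $Z$ are transversal, for instance disjoint;

b) $Z$ is contained in $C$ and $\dim Z<\dim C$.

\noindent Then the closure $\tilde C$ of $C\setminus Z$ in $\Bl_ZM$ is a center diffeomorphic to $\Bl_{C\cap Z}C$, the set $\beta_C^{-1}(Z)$ is a center in $\Bl_CM$, and
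\[
\Bl_{\tilde C}(\Bl_ZM)\approx\Bl_{\beta_C^{-1}(Z)}(\Bl_CM).
\]
In particular, $\Bl_{\tilde C}(\Bl_ZM)\succeq\Bl_CM$.
\end{lem}

\begin{proof}
We show that the identity of $M\setminus(C\cup Z)$ extends, locally over $M$, to a diffeomorphism between the two sides. These extensions are unique by density, so they glue. Only the points of $C\cap Z$ need attention.

a) Choose local coordinates $(x,y,z)$ with $C=\{z=0\}$ and $Z=\{y=0\}$. One blow-up affects only the variables $z$, and the other only the variables $y$. In either order we obtain
\[
\{(x,y,z,\ell,m)\;:\;y\in\ell,\ z\in m\},
\]
where $\ell$ and $m$ are lines through the origin. The assertions about the centers are clear in these coordinates.

b) Choose local coordinates $(x,y,z)$, with $y\in\R^a$ and $z\in\R^b$, such that $C=\{z=0\}$ and $Z=\{y=z=0\}$. Here $a,b\geq1$. Put $v=(y,z)$ and
\[
F=\{(x,v,L,m)\;:\;L\in\PP(\R^a\oplus\R^b),\ m\in\PP(\R^b),\ v\in L\subset\R^a\oplus m\}.
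\]
In $\Bl_ZM=\{(x,v,L):v\in L\}$, the set $\tilde C$ is defined by $L\subset\R^a$. So it is $\Bl_ZC$, and it is the inverse image of $\PP(\R^a)$ under the submersion $(x,v,L)\mapsto L$. The blow-up of $\PP(\R^a\oplus\R^b)$ along $\PP(\R^a)$ is $\{(L,m):L\subset\R^a\oplus m\}$. Hence the left-hand side is locally $F$.

On the other hand, $\Bl_CM=\{(x,v,m):v\in\R^a\oplus m\}$ is locally the total space of a vector bundle over the set of pairs $(x,m)$, and $\beta_C^{-1}(Z)$ is its zero section. Blowing up this section amounts to choosing a line $L$ in the fiber $\R^a\oplus m$ with $v\in L$. This gives $F$ again.
\end{proof}

\begin{rem}\label{rem:analytic}
If $M$, $C$ and $Z$ are real analytic, the coordinates above can be chosen analytic. Then $\tilde C$ is an analytic submanifold of $\Bl_ZM$.
\end{rem}

\subsection{Lifting a center}

The relation $\succeq$ is reflexive and transitive. Transversality allows one to carry a center up along it.

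\begin{lem}\label{lem:lift}
Let $N\succeq M$ and let $C\subset M$ be a connected center. There is a connected center $C'\subset N$ such that $\Bl_{C'}N\succeq\Bl_CM$.
\end{lem}

\begin{proof}
By induction on the number of blow-ups, we may assume that $N=\Bl_ZM$. By the transversality and isotopy extension theorems \cite[Chapters 3 and 8]{Hi76}, there is a diffeomorphism $h$ of $M$ such that $h(C)$ is transversal to $Z$. Since $\Bl_{h(C)}M\approx\Bl_CM$, we may replace $C$ by $h(C)$. Now take $C'=\tilde C$ in Lemma~\ref{lem:exchange}~a). It is connected because it is a blow-up of $C$.
\end{proof}

When $N$ is the real locus of a variety, one cannot in general move $C'$ to an algebraic subset. The obstruction in the next example is classical.

\begin{example}\label{ex:nonalg}
Let $\Gamma\subset\PP^4$ be a smooth plane cubic whose real locus has two components $\Gamma_1$ and $\Gamma_2$. Let $X=\Bl_\Gamma\PP^4$, with exceptional divisor $\pi\colon E\to\Gamma$. A rank two subbundle of the normal bundle of $\Gamma_1$ in $\RP^4$ determines a surface $C\subset E(\R)$, fibered in projective lines over $\Gamma_1$.

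Pull the mod $2$ class of $C$ back from $X(\R)$ to $E(\R)$, and push it forward by $\pi$. Since $E$ has odd degree on each of these lines, the result is $[\Gamma_1]\in H_1(\Gamma(\R);\Z_2)$. Both operations preserve classes of algebraic cycles \cite{BH61}. But the only algebraic classes in this group are $0$ and $[\Gamma_1]+[\Gamma_2]$. So $C$ is not isotopic to an algebraic subset of $X(\R)$.
\end{example}

\section{Algebraic domination of smooth blow-ups}\label{sec:alg}

In this section, $X$ is a smooth projective variety of dimension $n$ over $k$. We first treat the blow-up of $X(\R)$ along one connected center, and then pass to sequences of blow-ups.

\subsection{The Zariski closure of an analytic center}

The following statement is a variant of Nash's approximation argument \cite{Na52}. We give the proof in order to keep track of the field of definition.

\begin{lem}\label{lem:nash}
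Let $C\subset X(\R)$ be a nonempty connected center of dimension $d$. There are a diffeomorphism $h$ of $X(\R)$ and a subvariety $V\subset X$ of dimension $d$ such that $h(C)$ is a real analytic submanifold of $X(\R)$ contained in $V(\R)$.
\end{lem}

\begin{proof}
Remove from $X$ the zero set of the sum of the squares of the homogeneous coordinates. This leaves an affine open set $X^\circ\subset\mathbb{A}^s_k$ containing $X(\R)$. Put $r=n-d$ and
\[
T=\{(P,v)\in\mathcal{M}_s(\R)\times\R^s\;:\;P={}^tP=P^2,\ \mathrm{tr}\,P=r,\ Pv=v\}.
\]
This is the total space of the tautological bundle over the Grassmannian of $r$-planes in $\R^s$. Let $G\subset T$ be the zero section.

The normal spaces of $C$ in $X(\R)$ are $r$-planes in $\R^s$. So on a tubular neighborhood $U$ of $C$ there is a smooth map $g\colon U\to T$, transversal to $G$, with $g^{-1}(G)=C$. Choose a relatively compact neighborhood $U_1$ of $C$ in $U$ which is the trace on $X(\R)$ of finitely many open balls with rational centers and radii.

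Let $\rho$ be the nearest point retraction onto $T$. It is defined and analytic in a neighborhood of $T$. Choose a polynomial map $p$ with rational coefficients which is $\mathcal{C}^1$-close to $g$ on $\overline{U}_1$. If it is close enough, all the maps
\[
g_t=\rho\circ((1-t)g+tp),\qquad0\leq t\leq1,
\]
are transversal to $G$ on $\overline{U}_1$ and avoid $G$ on $\overline{U}_1\setminus U_1$. The sets $g_t^{-1}(G)\cap U_1$ then form a smooth isotopy of compact submanifolds. By isotopy extension, the analytic submanifold $C'=g_1^{-1}(G)\cap U_1$ equals $h(C)$ for some diffeomorphism $h$ of $X(\R)$.

A point $x\in U_1$ lies in $C'$ exactly when some point of $G$ minimizes the distance from $p(x)$ to $T$. By quantifier elimination \cite[\S\,5.2]{BCR}, the set $C'$ is semialgebraic and defined over $k$.

Let $V$ be the Zariski closure of $C'$ in the $k$-scheme $X$, with its reduced structure. It is integral, because the analytic functions on the connected manifold $C'$ form a domain. Clearly $\dim V\geq d$. Conversely, take any $d+1$ of the affine coordinates. The corresponding projection of $C'$ to $\R^{d+1}$ has measure zero, hence empty interior, and it is semialgebraic over $k$. It is therefore contained in the zero set of a nonzero polynomial with coefficients in $k$. So any $d+1$ coordinates are algebraically dependent in $k(V)$, and $\dim V\leq d$.
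\end{proof}

We have no control over the remaining points of $V$. Other real or non-real sheets of $V$ may cross $C$ and be arbitrarily singular there.

\subsection{Equimultiple centers}

Let $A$ be a reduced complex analytic set of pure dimension $d$ in a complex manifold. We write $\mu_q(A)$ for its multiplicity at a point $q$, with $\mu_q(A)=0$ if $q\notin A$. The function $q\mapsto\mu_q(A)$ is upper semicontinuous. If $A'$ is another such set of dimension $d$, having no component in common with $A$, then $\mu_q(A\cup A')=\mu_q(A)+\mu_q(A')$, see \cite[\S\,11]{Ch89}. For an algebraic variety, $\mu_q$ is the multiplicity of the local ring at $q$.

We say that $V$ is \emph{equimultiple} along a subvariety $Z\subset V$ if $q\mapsto\mu_q(V(\C))$ is locally constant on $Z(\C)$. We use resolution of singularities in the following form.

\begin{thm}[Hironaka {\cite[Main Theorem I$^*$]{Hi64}}]\label{thm:hironaka}
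Let $V$ be an integral scheme of finite type over a field of characteristic zero. There is a sequence $V_m\to\cdots\to V_0=V$, with $V_m$ smooth, in which $V_{i+1}$ is the blow-up of $V_i$ along a smooth closed subscheme $Z_i\subsetneq V_i$, and $V_i$ is normally flat along $Z_i$.
\end{thm}

We may take each $Z_i$ irreducible, by blowing up its components in turn. Normal flatness is preserved by extension of the base field. It implies that the Hilbert--Samuel function, and hence the multiplicity, is locally constant on the closed points of the center \cite[Chapter II]{Hi64}. So for $k\subset\R$, each $V_i$ is equimultiple along $Z_i$.

It is classical that an equimultiple center lies in every local branch of $V$. Here is the consequence for real loci.

\begin{lem}\label{lem:branch}
Let $V\subset X$ be a subvariety of dimension $d$, and let $C\subset V(\R)$ be a compact analytic submanifold of $X(\R)$ of dimension $d$. Let $Z\subset V$ be a smooth subvariety along which $V$ is equimultiple. Then every connected component of $Z(\R)$ is either contained in $C$ or disjoint from $C$.
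\end{lem}

\begin{proof}
The set $C\cap Z(\R)$ is closed in $Z(\R)$. We show that it is open. Let $p$ be one of its points, and choose analytic coordinates on $X(\R)$ at $p$ in which $C$ is a linear subspace. They extend to holomorphic coordinates on a small polydisc $\Omega\subset X(\C)$, in which $X(\R)\cap\Omega$ is the set of points with real coordinates. Let $A\subset\Omega$ be the complexification of this linear subspace, so that $A\cap X(\R)=C\cap\Omega$.

The local equations of $V$ vanish on $C\cap\Omega$, hence on $A$. Since $V(\C)$ has pure dimension $d$, the set $A$ is an irreducible component of $V(\C)\cap\Omega$. Let $A'$ be the union of the other components. For $q\in Z(\C)$ close to $p$, equimultiplicity and semicontinuity give
\[
\mu_q(A)+\mu_q(A')=1+\mu_p(A')\qquad\text{and}\qquad\mu_q(A')\leq\mu_p(A').
\]
So $\mu_q(A)\geq1$, that is, $q\in A$. If $q$ is real, it follows that $q\in C$.
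\end{proof}

\subsection{Construction of the algebraic tower}\label{sub:construction}

Let $C\subset X(\R)$ be a nonempty connected center of dimension $d$. We attach to it an algebraic tower $X'\to X$ in three steps.

1) Take $h$ and $V$ as in Lemma~\ref{lem:nash}. Put $X_0=X$, $V_0=V$ and $C_0=h(C)$.

2) Take a resolution $V_m\to\cdots\to V_0$ as in Theorem~\ref{thm:hironaka}, with centers $Z_i\subsetneq V_i$. Put $X_{i+1}=\Bl_{Z_i}X_i$, and identify $V_{i+1}$ with the proper transform of $V_i$ in $X_{i+1}$.

3) Let $X'$ be the blow-up of $X_m$ along the smooth subvariety $V_m$.

\begin{prop}\label{prop:onestep}
The variety $X'$ satisfies $X'(\R)\succeq\Bl_CX(\R)$.
\end{prop}

\begin{proof}
We construct by induction connected analytic centers $C_i\subset X_i(\R)$ of dimension $d$, contained in $V_i(\R)$, such that
\begin{equation}\label{eq:step}
\Bl_{C_{i+1}}X_{i+1}(\R)\succeq\Bl_{C_i}X_i(\R),\qquad0\leq i<m.
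\end{equation}

Assume that $C_i$ is given. By Lemma~\ref{lem:branch}, we can write $Z_i(\R)=Z'\sqcup Z''$, where $Z'$ and $Z''$ are unions of connected components, $Z'\subset C_i$ and $Z''\cap C_i=\emptyset$. Moreover $\dim Z_i<d$, since $V_i$ is integral of dimension $d$.

The manifold $X_{i+1}(\R)$ is obtained from $X_i(\R)$ by blowing up $Z'$ and then $Z''$. Let $C_{i+1}$ be the closure of $C_i\setminus Z'$ in it. Lemma~\ref{lem:exchange}~b) applies to the first blow-up and Lemma~\ref{lem:exchange}~a) to the second. They show that $C_{i+1}$ is a center diffeomorphic to $\Bl_{Z'}C_i$, hence connected, and that \eqref{eq:step} holds. It is analytic by Remark~\ref{rem:analytic}. Finally, $C_i\setminus Z'$ is contained in $(V_i\setminus Z_i)(\R)$, so its closure $C_{i+1}$ lies in $V_{i+1}(\R)$. This completes the induction.

Now $V_m(\R)$ is a manifold of dimension $d$, and $C_m$ is a compact connected submanifold of it of the same dimension. So $C_m$ is a connected component of $V_m(\R)$. Blowing up this component first, and then using \eqref{eq:step}, we obtain
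\[
X'(\R)=\Bl_{V_m(\R)}X_m(\R)\succeq\Bl_{C_m}X_m(\R)\succeq\Bl_{C_0}X(\R)\approx\Bl_CX(\R).\qedhere
\]
\end{proof}

\begin{example}\label{ex:quartic}
In the plane $\{z=0\}$ of $\R^3\subset\RP^3$, consider the two analytic ovals
\[
C_\pm=\{x^2+y^2-4=\pm x\sqrt{1+y^2}\}.
\]
Each has as Zariski closure the irreducible quartic $V$ with equation $(x^2+y^2-4)^2=x^2(1+y^2)$. The only singularities of $V$ are the two nodes $(0,\pm2,0)$, where the ovals cross. For $C=C_+$, the construction blows up these two points of $\PP^3$ and then the proper transform of $V$. The resulting real locus is obtained from $\Bl_{C_+}\RP^3$ by blowing up two fibers of the exceptional torus and then the transform of $C_-$.
\end{example}

\subsection{Sequences of blow-ups}

Let us say that a manifold $M$ is \emph{dominated from $X$} if there is an algebraic tower $X'\to X$ with $X'(\R)\succeq M$.

\begin{prop}\label{prop:invariance}
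Let $C$ be a center in a manifold $M$. Then $M$ is dominated from $X$ if and only if $\Bl_CM$ is dominated from $X$.
\end{prop}

\begin{proof}
One implication follows from $\Bl_CM\succeq M$. For the other, we may assume that $C$ is nonempty and connected. Let $X'\to X$ be an algebraic tower with $X'(\R)\succeq M$. Lemma~\ref{lem:lift} provides a connected center $C'\subset X'(\R)$ with $\Bl_{C'}X'(\R)\succeq\Bl_CM$. Proposition~\ref{prop:onestep}, applied to $X'$ and $C'$, provides an algebraic tower $X''\to X'$ such that
\[
X''(\R)\succeq\Bl_{C'}X'(\R)\succeq\Bl_CM.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cofinal}]
The manifold $X(\R)$ is dominated from $X$. Apply Proposition~\ref{prop:invariance} to each of the blow-ups leading from $X(\R)$ to $N$.
\end{proof}

\section{Rational models up to blow-ups}\label{sec:models}

\subsection{Models in a given birational class}

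We now bring in the topological Nash conjecture.

\begin{thm}[Mikhalkin \cite{Mi97}]\label{thm:mikhalkin}
Let $M$ and $M'$ be closed connected $\mathcal{C}^\infty$-manifolds of the same dimension. There is a finite sequence of manifolds $M=M_0,M_1,\ldots,M_l=M'$ such that, for each $i<l$, one of $M_i$ and $M_{i+1}$ is diffeomorphic to the blow-up of the other along a closed $\mathcal{C}^\infty$-submanifold.
\end{thm}

Together with Proposition~\ref{prop:invariance}, it shows that up to blow-ups a birational class constrains only the dimension and the number of components of the real locus.

\begin{thm}\label{thm:class}
Let $X$ be a smooth projective variety of dimension $n\geq1$ over a subfield $k$ of $\R$, and let $M$ be a manifold of dimension $n$. The following are equivalent:

1) $M$ and $X(\R)$ have the same number of connected components.

2) There is an algebraic tower $X'\to X$ with $X'(\R)\succeq M$.

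3) There is a smooth projective real variety $X'$, birational to $X$ over $\R$, with $X'(\R)\succeq M$.
\end{thm}

\begin{proof}
Assume 1). Applying Theorem~\ref{thm:mikhalkin} to one component at a time, we join $X(\R)$ to $M$ by blow-ups and blow-downs. The first manifold in this sequence is dominated from $X$. By Proposition~\ref{prop:invariance}, so are all the others. This gives 2).

Clearly 2) implies 3). Finally, the number of components of the real locus is a birational invariant of smooth projective real varieties \cite[Theorem 3.4.12]{BCR}, and $\mathcal{C}^\infty$ blow-ups do not change the number of components. So 3) implies 1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=\Q$ and $X=\PP^n_\Q$ in Theorem~\ref{thm:class}.
\end{proof}

\subsection{Two consequences}

A single infinite tower serves for all manifolds of a given dimension.

\begin{cor}\label{cor:universal}
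For every $n\geq1$, there are algebraic towers $\cdots\to X_2\to X_1\to\PP^n_\Q$ such that every connected $n$-manifold $M$ satisfies $X_i(\R)\succeq M$ for all sufficiently large $i$. Each $X_i(\Q)$ is dense in $X_i(\R)$.
\end{cor}

\begin{proof}
Closed connected $n$-manifolds fall into countably many diffeomorphism types $M_1,M_2,\ldots$ Put $X_0=\PP^n_\Q$. Since $X_{i-1}(\R)$ is connected, Theorem~\ref{thm:class} gives an algebraic tower $X_i\to X_{i-1}$ with $X_i(\R)\succeq M_i$. Then $X_j(\R)\succeq M_i$ for all $j\geq i$.

The variety $X_i$ has a dense Zariski open subset isomorphic over $\Q$ to an open subset of $\PP^n$. The real points of this subset are dense in $X_i(\R)$ because $X_i$ is smooth, and they are limits of rational points.
\end{proof}

We also obtain a rational form of Thom's solution of the mod $2$ Steenrod problem.

\begin{cor}\label{cor:steenrod}
Let $T$ be a path-connected topological space, and let $\alpha\in H_n(T;\Z_2)$ with $n\geq1$. There are an algebraic tower $X\to\PP^n_\Q$ and a continuous map $f\colon X(\R)\to T$ such that $f_*[X(\R)]=\alpha$.
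\end{cor}

\begin{proof}
By Thom's theorem \cite{Th54}, we have $\alpha=g_*[M]$ for some continuous map $g$ from a closed $n$-manifold $M$ to $T$. Taking connected sums along paths in $T$, we may assume that $M$ is connected. Let $X$ be given by Theorem~\ref{thm:main}, and let $\beta\colon X(\R)\to M$ be the corresponding composition of blow-downs. It is a diffeomorphism over a dense open subset of $M$, so $\beta_*[X(\R)]=[M]$. Take $f=g\circ\beta$.
\end{proof}

\subsection{Limits of the construction}

The map $\beta\colon X(\R)\to M$ is only smooth, and we do not claim that it extends to an algebraic contraction of $X$. So Theorem~\ref{thm:main} does not settle the higher-dimensional case of the non-projective problem solved by Koll\'ar for threefolds. Our construction also gives no control over the position of the centers in $M$.

\begin{question}
In Theorem~\ref{thm:main}, can all the centers be taken to lie over a ball in $M$, whatever the dimension?
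\end{question}

Each application of Proposition~\ref{prop:onestep} may add new centers, such as the oval $C_-$ of Example~\ref{ex:quartic}. For this reason, applying Theorem~\ref{thm:class} alternately to two varieties need not lead to diffeomorphic real loci.

\begin{question}
Let $X$ and $Y$ be smooth projective real varieties of the same dimension, with nonempty connected real loci. Are there algebraic towers $X'\to X$ and $Y'\to Y$ such that $X'(\R)\approx Y'(\R)$?
\end{question}

\end{document}
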